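\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\dv{\operatorname{div}}
\def\cH{\mathcal H}
\def\cW{\mathcal W}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\fD{\mathfrak D}
\def\sM{\mathsf M}
\def\sv{\mathsf v}
\def\sz{\mathsf z}
\def\se{\mathsf e}
\def\sr{\mathsf r}
\def\bY{\mathbf Y}

\begin{document}

\begin{center}
{\LARGE\bf The well-posedness threshold for the plasma-vacuum}\\[6pt]
{\LARGE\bf interface problem in ideal compressible MHD}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}
\centerline{\bf\large Abstract}
\noindent
We consider a three-dimensional ideal compressible plasma separated from a perfectly conducting wall by a vacuum magnetic field. With frozen coefficients, this free boundary problem is ill-posed wherever the two magnetic fields are collinear and the Taylor coefficient $a$ is negative. We show that the true criterion is different. It depends on the speed with which a collinear point slides along its field line. If this speed exceeds the Alfv\'en speed, the point is harmless for every value of $a$. If it is below the Alfv\'en speed, the threshold is $a=-\sqrt{\fD}$, where $\fD>0$ is given by Lie brackets. We prove local existence and uniqueness for the nonlinear problem when all collinear points are on the stable side, and generic non-existence in Sobolev spaces when one of them is on the unstable side. For fields that do not vanish on the interface, only the two cases of equality are left out.

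\section{Introduction}

Smooth flows of an ideal compressible plasma are governed by
\begin{equation}\label{mhd}
\begin{gathered}
\frac{d\rho}{dt}+\rho\dv v=0,\qquad \rho\frac{dv}{dt}-(H\cdot\nabla)H+\nabla q=\rho\mathcal G,\\
\frac{dH}{dt}-(H\cdot\nabla)v+H\dv v=0,\qquad \frac{dS}{dt}=0,\qquad \dv H=0 .
\end{gathered}
\end{equation}
Here $d/dt=\partial_t+v\cdot\nabla$, $q=p(\rho,S)+\frac12|H|^2$ is the total pressure, and $\mathcal G$ is a constant gravitational field, possibly zero. We assume that $\rho>0$ and $c^2=p_\rho>0$ up to the boundary.

In the confinement model of \cite{BFKK} the plasma fills a domain $\Omega^+(t)\Subset\Omega$, where $\Omega\subset\mathbb R^3$ is a smooth bounded vessel. The vacuum region $\Omega^-(t)=\Omega\setminus\overline{\Omega^+(t)}$ is connected. The interface $\Sigma(t)=\partial\Omega^+(t)$ moves with the plasma, and $n$ denotes its normal pointing into the vacuum. The vacuum field $\cH$ and the boundary conditions are given by
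\begin{equation}\label{vac}
\begin{gathered}
\nabla\times\cH=0,\quad \dv\cH=0\quad\text{in }\Omega^-(t),\qquad \cH\text{ is tangent to }\partial\Omega,\\
H\cdot n=\cH\cdot n=0,\qquad q=\tfrac12|\cH|^2\quad\text{on }\Sigma(t).
\end{gathered}
\end{equation}
The magnetic fluxes in the vacuum are conserved. That is, the integrals $\int_{\Omega^-(t)}\cH\cdot h_i\,dx$ are prescribed constants, where the $h_i$ are fixed curl-free fields representing a basis of the first cohomology of the vacuum region. Then $\cH$ is determined by $\Sigma(t)$.

Trakhinin \cite{T10} found two conditions under which the linearized problem with frozen coefficients is well-posed. The first is non-collinearity, $H\times\cH\ne0$ on $\Sigma$. The second is the Rayleigh--Taylor sign condition $a>0$, where
\[
a=-\partial_n\bigl(q-\tfrac12|\cH|^2\bigr)\big|_\Sigma .
\]
Under non-collinearity, Secchi and Trakhinin \cite{ST1,ST2} solved the nonlinear problem in a slab; for incompressible plasmas see \cite{SWZ,LX}. The sign condition was used for $\cH\equiv0$ in \cite{TW,LZ}, and the planar problem was treated in \cite{MSTTY}. In \cite{T16} an a priori estimate was derived for $a>0$ and fields that are collinear everywhere. It was also shown there that the frozen coefficient problem is ill-posed at collinear points with $a<0$, and it was conjectured that $a>0$ at the collinear points suffices for the nonlinear problem. Nonlinear ill-posedness is known for certain incompressible flows \cite{Eb,HL}. A recent survey is in the introduction of \cite{STW}.

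We determine what happens at a collinear point, including the case when both conditions of \cite{T10} fail. Throughout, $H$ and $\cH$ do not vanish on the initial interface. At a collinear point let $\omega$ be a unit tangent vector orthogonal to both fields, and put
\begin{equation}\label{inv}
\kappa=\omega\cdot\bigl((H\cdot\nabla)\cH-(\cH\cdot\nabla)H\bigr),\qquad
\beta=\omega\cdot\Bigl(\frac{d\cH}{dt}-(\cH\cdot\nabla)v\Bigr),\qquad
\fD=\kappa^2-\rho\beta^2 .
\end{equation}
These numbers are determined by the initial data. The number $\beta$ is a component of $\partial_t\cH-\nabla\times(v\times\cH)$, the coefficient of the boundary integral that could not be estimated in \cite{T10}. Relative to the plasma, the collinear point slides along its field line with speed $|H\beta/\kappa|$, while the Alfv\'en speed is $c_A=|H|/\sqrt\rho$. We therefore call the point \emph{super-Alfv\'enic} if $\fD<0$ and \emph{sub-Alfv\'enic} if $\fD>0$. Our result is the following alternative.

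\medskip
\noindent\emph{The problem is well-posed if every collinear point is either super-Alfv\'enic, or sub-Alfv\'enic with $a+\sqrt\fD>0$. It is ill-posed if some collinear point is sub-Alfv\'enic with $a+\sqrt\fD<0$.}
\medskip

The guiding idea comes from scalar hyperbolic equations. The interface behaves like a solution of an equation with symbol $\rho\tau^2-(H\cdot k)^2-(\cH\cdot k)^2-a|k|$, which has double characteristics over the collinear points. The case $\fD<0$ corresponds to effective hyperbolicity, and our weight for it is modeled on those of that theory \cite{Iw,Ni}. The inequality $a+\sqrt\fD>0$ corresponds to the conditions of Ivrii--Petkov \cite{IP}, H\"ormander \cite{Ho} and Melin \cite{Me}. These results do not apply directly, because the interface is coupled to the plasma waves through a characteristic boundary.

For $\fD>0$ we use a multiplier that follows the collinear point. It is a form of the secondary symmetrization of \cite{T05}. Its energy is indefinite once the point is faster than the slow magnetosonic waves, and these waves need a separate argument. The use of the Nash--Moser method in Lagrangian variables follows Lindblad \cite{Lind}. The non-existence proof is in the spirit of \cite{IP,Met,LNT}.

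Section 2 contains the linearized problem and the statements. In Section 3 we prove the key estimate near a collinear point. Well-posedness is proved in Section 4 and non-existence in Section 5. Section 6 lists what remains open.

\section{Linearized problem and main results}

\subsection{Reduction to a fixed domain}

Write $\Omega^+=\Omega^+(0)$ and $\Sigma=\Sigma(0)$. The data $U_0=(\rho_0,v_0,H_0,S_0)$ satisfy $\dv H_0=0$ and $H_0\cdot n=0$. Let $\eta(t,y)$ be the flow map, $J=\det\nabla_y\eta$, $B=H_0/\rho_0$ and $X=B\cdot\nabla_y$. The field $X$ is tangent to $\Sigma$ and skew-adjoint for the measure $\rho_0\,dy$. We have $\rho=\rho_0/J$, $H=\rho X\eta$ and $S=S_0$. The problem is thus equivalent to
\begin{equation}\label{NL}
\begin{gathered}
\mathbb P(\eta):=\eta_{tt}+\rho^{-1}\nabla q-XH-\mathcal G=0\ \text{ in }\Omega^+,\qquad
\mathbb B(\eta):=q-\tfrac12|\cH|^2=0\ \text{ on }\Sigma,\\
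\eta(0,y)=y,\qquad \eta_t(0,y)=v_0(y),
\end{gathered}
\end{equation}
where $\nabla$ is the Eulerian gradient.

Extend smooth data to $\mathbb R^3$, cut off $\mathcal G$ far away, and solve the Cauchy problem for the symmetric hyperbolic evolution equations in \eqref{mhd} on an interval $[-T_0,T_0]$, see \cite{Ka}. The resulting flow map $\eta^a$ satisfies $\mathbb P(\eta^a)=0$. The data are called \emph{compatible} if $\mathbb B(\eta^a)$ vanishes to infinite order at $t=0$. This depends only on the Taylor series of the data along $\Sigma$.

\subsection{Norms and the basic state}

Let $Z_0=\partial_t$, and let $Z_1,\dots,Z_r$ generate the smooth vector fields on $\overline{\Omega^+}$ that are tangent to $\Sigma$. The norm of the anisotropic space $H^m_*$ on $(-T_0,T)\times\Omega^+$ is
\[
\|u\|_m=\sum_{|\alpha|+2j\le m}\|Z^\alpha\partial_n^ju\|_{L^2}.
\]
For functions on $(-T_0,T)\times\Sigma$ the same symbol denotes the usual Sobolev norm. The index $m$ of these norms is even. The letter $d$ denotes a large even integer that does not depend on the order of the estimate; it may be increased finitely many times.

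A \emph{basic state} is $\eta=\eta^a+u$, where $u$ is smooth, $u=0$ for $t<0$, $\|u\|_d\le1$, and $T$ is small. We use two standard facts.

(F1) The norms $\|\cdot\|_m$ satisfy the interpolation inequalities. On functions vanishing for $t<0$ there are smoothing operators with
$\|S_\theta u\|_m\le C\theta^{(m-l)_+}\|u\|_l$, and $\|u-S_\theta u\|_l\le C\theta^{l-m}\|u\|_m$ for $l\le m$, see \cite{Al,T09}. Together with $H^6_*\subset L^\infty$, interpolation gives the usual tame estimates for products and compositions.

(F2) Pulled back to $\Omega^-(0)$, the Neumann problem in $\Omega^-(t)$ has coefficients that are smooth functions of the gradient of an extension of $\eta|_\Sigma$. Hence $\cH$ is a smooth tame function of $\eta|_\Sigma$, see \cite{Ham}. The Neumann-to-Dirichlet operator is pseudodifferential of order $-1$, and so are its $j$-fold commutators with the $Z_i$. Any fixed seminorm of such a commutator is at most $C_j\|\eta\|_{j+d}$.

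\subsection{Linearized problem}

Let $\zeta$ be a variation of $\eta$. Set
$\dot H=\rho X\zeta-H\dv\zeta$ and $\pi=-\rho c^2\dv\zeta+H\cdot\dot H-\zeta\cdot\nabla q$,
so that $\pi$ is the Eulerian variation of $q$. As in \cite{FR},
\[
\mathbb P'\zeta=\zeta_{tt}+\rho^{-1}\bigl(\nabla\pi+(\nabla^2q)\zeta+\nabla q\dv\zeta\bigr)-X\dot H .
\]

Let $\varphi=\zeta\cdot n$. Let $\cH_i$ be the harmonic field tangent to $\partial\Omega^-(t)$ in the class of $h_i$, and let $L_{ij}=\int\cH_i\cdot\cH_j\,dx$. The variation of $L_{ij}$ is $-\int_{\Sigma(t)}\varphi\,\cH_i\cdot\cH_j$. Since the fluxes are fixed, the Eulerian variation of $\cH$ is
\[
\nabla A+\sum_{i,j}(L^{-1})_{ij}\,\cH_i\int_{\Sigma(t)}\varphi\,\cH\cdot\cH_j ,
\]
where $A$ is harmonic, $\partial_nA=\dv_{\Sigma(t)}(\varphi\cH)$ on $\Sigma(t)$, and the normal derivative of $A$ vanishes on the wall.

We pass to the vector density $\xi=J(\nabla_y\eta)^{-1}\zeta$. Then $\dv_y\xi=J\dv\zeta$, and the normal trace $\phi$ of $\xi$ satisfies $\phi\,dS_0=\varphi\,dS$. Let $b$ be the pull-back of $\cH|_{\Sigma(t)}$ to $\Sigma$, and put $Y\phi=\dv_\Sigma(\phi b)$. We obtain
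\begin{equation}\label{Bprime}
\mathbb B'\zeta=\mathbb B'_e\zeta+\zeta_{\rm tan}\cdot\nabla_{\Sigma(t)}\mathbb B(\eta),\qquad
\mathbb B'_e\zeta=\pi-\cW\phi,\qquad \cW=a'+\mathcal K+Y^*\cN Y .
\end{equation}
Here $a'=a\,dS_0/dS$, and $\mathcal K$ is a symmetric operator with a smooth kernel. The operator $\cN$ is the Neumann-to-Dirichlet operator. It is symmetric, $\langle\cN w,w\rangle\simeq\|w\|^2_{H^{-1/2}}$ for $w$ of mean zero, and at $t=0$ its principal symbol is $|k|^{-1}$.

For $\zeta_1,\zeta_2$ the quantity $\int\rho_0(\mathbb P'\zeta_1-\partial_t^2\zeta_1)\cdot\zeta_2\,dy-\int_\Sigma\pi_1\phi_2\,dS_0$ equals the integral over $\Omega^+(t)$ of
\[
\rho c^2\dv\zeta_1\dv\zeta_2+\dot H_1\cdot\dot H_2+(\zeta_1\cdot\nabla q)\dv\zeta_2+(\zeta_2\cdot\nabla q)\dv\zeta_1+\zeta_2\cdot(\nabla^2q)\zeta_1 .
\]
This expression is symmetric, which gives Green's formula for the pair $(\mathbb P',\mathbb B'_e)$.

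From now on $\nabla$ and $\dv$ refer to $y$. Define
\[
\sM=\frac\rho J(\nabla\eta)^{\sf T}\nabla\eta,\quad
\sr=\frac J{\rho c^2+|H|^2},\quad \se=\sr\rho\,\sM B,\quad
\sM_T=\rho\sM-\frac{\se\otimes\se}{\sr},\quad \mu=\frac{\rho c^2}{\rho c^2+|H|^2}.
\]
Then $\mu\rho\sM\le\sM_T\le\rho\sM$, $\sM_TB=\mu\rho\sM B$ and $\se\cdot B=1-\mu$. We multiply $\mathbb P'\zeta$ by $\rho(\nabla\eta)^{\sf T}$ and express $\dv\xi$ through $\pi$. The problem for $(\mathbb P',\mathbb B_e')$ becomes the case $h=0$ of
\begin{align}
\sM\xi_{tt}-\sM_TX^2\xi+\nabla\pi-\se X\pi+\mathsf C(\xi,\xi_t,X\xi,\pi)&=f\quad\text{in }\Omega^+,\label{L1}\\
\dv\xi-\se\cdot X\xi+\sr\pi+\mathsf c\cdot\xi&=h\quad\text{in }\Omega^+,\label{L2}\\
\pi-\cW\phi&=g\quad\text{on }\Sigma .\label{L3}
\end{align}
The terms with $\mathsf C$ and $\mathsf c$ are linear and of order zero in their arguments. Normal derivatives enter only through $\nabla\pi$, $\dv\xi$ and the tangent field $X$.

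For the existence proof we allow a small $\epsilon_1\ge0$ and replace $Y^*\cN Y$ by $\bY^*\cN\bY$, where $\bY=(Y,\sqrt{\epsilon_1}Z_1,\dots,\sqrt{\epsilon_1}Z_r)$ and $Z_j\phi$ means $\dv_\Sigma(\phi Z_j)$. Unless stated otherwise, constants do not depend on $\epsilon_1$.

\subsection{Main results}

We say that the data are \emph{stable} if at every collinear point of $\Sigma$
\begin{equation}\label{stab}
\text{either}\qquad \fD<0,\qquad\text{or}\qquad \fD>0\ \text{ and }\ a+\sqrt\fD>0 .
\end{equation}

\begin{theorem}\label{t1}
Let the data be smooth, compatible and stable. Then problem \eqref{NL} has a unique smooth solution on some interval $[0,T]$. Moreover, there is a number $d$ such that the same $T$ serves for all smooth compatible data that are close to $U_0$ in $H^d(\Omega^+)$. For such data $\|\eta\|_m$ is bounded in terms of $m$ and the $H^{m+d}$ norm of the data.
\end{theorem}

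Adding $w\in C_0^\infty(\Omega^+)$ to $v_0$ preserves compatibility. By approximation, stable data with velocity $v_0+w$ therefore have a solution in $H^m_*$, for large $m$, whenever $w\in H_0^{m+d}(\Omega^+)$ is small in $H^d$. Beyond the threshold this fails for every $d$.

\begin{theorem}\label{t2}
Let the data be smooth and compatible, and suppose that $\fD>0$ and $a+\sqrt\fD<0$ at some collinear point. There is an absolute constant $c_0$ such that the following holds for $s\le m\le\frac32s-c_0$. The set of $w\in H^m_0(\Omega^+)$ for which problem \eqref{NL} with initial velocity $v_0+w$ has a solution in $H^s_*((0,T)\times\Omega^+)$ for some $T>0$ is meagre.
\end{theorem}

Theorem \ref{t1} rests on the following linear result.

\begin{theorem}\label{t3}
Let the data be stable and let $\eta$ be a basic state. For smooth $(f,g)$ vanishing for $t<0$, the problem $\mathbb P'\zeta=f$, $\mathbb B'_e\zeta=g$ has a unique smooth solution vanishing for $t<0$, and
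\begin{equation}\label{tame}
\|\zeta\|_m\le C_m\bigl(\|(f,g)\|_{m+d}+\|\eta\|_{m+d}\|(f,g)\|_d\bigr).
\end{equation}
\end{theorem}

\begin{remark}{\rm
All the regimes occur. Take an axisymmetric solid torus in an axisymmetric vessel. Let $\cH=e_\vartheta/r$, where $\vartheta$ is the toroidal angle, and let $e_p$ be the unit poloidal vector on $\Sigma$. Prescribe $H_0=l_1(e_\vartheta+\sin\vartheta\,e_p)$ and $v_0=l_2\sin\vartheta\,e_p$ on $\Sigma$, with a small $l_1\ne0$. The fields are collinear on the two circles $\sin\vartheta=0$, where $\fD=(l_1^2-\rho l_2^2)/r^4$. The function $a$ can be prescribed freely through $\partial_nq$. Indeed, the $j$th compatibility condition can be solved for $\partial_n^jq$ if $j$ is even and for $\partial_n^j(v_0\cdot n)$ if $j$ is odd, so Borel's lemma gives compatible data. In particular, Theorem \ref{t1} covers data with $a<0$ on the whole interface, whose frozen coefficient problem is ill-posed along two curves.}
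\end{remark}

\section{The estimate near a collinear point}

\subsection{Localization}

Fix a collinear point at which \eqref{stab} holds. Choose coordinates centered there and orthonormal at the origin, in which $\Omega^+=\{y_1>0\}$ and $X=B_0\partial_2$ with a constant $B_0>0$. We transform $\xi$ and $\phi$ as densities. Then \eqref{L1}--\eqref{L3} keep their form, and $\phi=-\xi^1$. At $t=0$, $y=0$ we have
\begin{equation}\label{base}
\sM=\rho I,\quad \sM_T=\rho^2\operatorname{diag}(1,\mu,1),\quad \rho B_0=|H|,\quad b_3=0,\quad \partial_tb_3=\beta,\quad \rho Xb_3=\kappa .
\end{equation}
These values are the same for all basic states.

Let $(\tau,k')=(\tau,k_2,k_3)$ be dual to $(t,y')=(t,y_2,y_3)$. For a symbol $p$, let $p^\lambda$ be the operator obtained by replacing $(\tau,k')$ with $(D_t,D')/\lambda$. Let $\psi_\lambda(t)$ be a standard cut-off that equals $1$ for $T-t\ge2\lambda^{-0.55}$ and $0$ for $T-t\le\lambda^{-0.55}$. Put
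\[
\cS=\sum_{|\alpha|\le3}\|Z^\alpha(\xi,\dv\xi,\pi,\nabla\pi)\|_{L^2((0,T)\times\Omega^+)} .
\]

\begin{proposition}\label{p1}
There are a number $d$ and cut-off symbols $p_0(t,y',\tau,k')$, $p_1(y,k')$, equal to $1$ near the point $t=y=\tau=0$, $k'=(0,1)$, with the following property. For small $T$ and large $\lambda$, every solution of \eqref{L1}--\eqref{L3} that vanishes for $t<0$ satisfies
\[
\|p_0^\lambda\psi_\lambda\phi\|_{L^2}\le\lambda^d\,\|p_1^\lambda(f,h,\partial_th,g)\|_{L^2(t<T)}+\lambda^{-7}\cS .
\]
\end{proposition}

We use small parameters $\epsilon,\delta$ and large parameters $N,R,K,L$. They are chosen in this order, and then $\lambda\to\infty$. In this section $C$ and $\lesssim$ denote constants independent of these parameters, and $o(1)$ refers to $\lambda\to\infty$.

A term is \emph{negligible} if it is $O(\lambda^{-K'}\cS)$, where $K'$ can be made as large as we wish by using more derivatives of the coefficients. Such terms are omitted. Only one finite value of $K'$ is needed, so everything is uniform over basic states. The coefficients are extended to $t>T$. Commutators are computed from the expansion $m(D)c\sim\sum(D^\alpha c)\,m^{(\alpha)}(D)/\alpha!$ and its analogue for $\cN$.

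A pair $(\xi,\pi)$ on $\mathbb R\times\mathbb R^3_+$ is \emph{localized} if, up to negligible terms, it is supported in $|t|+|y|\le3\epsilon$ and its tangential Fourier transform is supported in
\[
|\tau|+|k_2|+|k_3-\lambda|\le3\epsilon\lambda .
\]
On such pairs each coefficient may be replaced by its value at the origin, with an error $O(\epsilon)$. Set
\[
\gamma=L\log\lambda,\qquad \Gamma(t)=\gamma+K\bigl((T-t)^2+\lambda^{-1.2}\bigr)^{-1/2},\qquad\partial_\Gamma=\partial_t+\Gamma .
\]
Then $\gamma\le\Gamma\le2K\lambda^{0.6}$, $|\Gamma'|\le\Gamma^2/K$ and $|\Gamma^{(j)}|\le C_j\Gamma^{j+1}$. With $\sv=\partial_\Gamma\xi$ and $\sz=X\xi$, consider the damped system
\begin{equation}\label{D}
\sM\partial_\Gamma\sv-\sM_TX\sz+\nabla\pi-\se X\pi=f,\qquad
\dv\xi-\se\cdot\sz+\sr\pi=h,\qquad \pi|_{y_1=0}=\cW\phi+g .
\end{equation}
We collect the unknowns and the sources into
\[
U=(\Gamma\xi,\sv,\sz,\pi,\dv\xi;\ \phi,\lambda^{-1/2}\bY\phi),\qquad
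F=(f,\partial_\Gamma h,Xh,\Gamma h;\ \lambda^{1/2}g).
\]
Here $\|\cdot\|$ is the space-time $L^2$ norm, taken on the boundary for the components after the semicolon. We put $[U]=\|\Gamma^{1/2}U\|$ and $[F]_*=\|\Gamma^{-1/2}F\|$. Note that $\|U\|^2\le\gamma^{-1}[U]^2$.

\begin{lemma}\label{core}
Localized solutions of \eqref{D} satisfy $[WU]\le C[WF]_*$. Here $W=1$ if $\fD>0$. If $\fD<0$, then $W$ is the multiplier \eqref{W} below, which satisfies $\lambda^{-N}\le W\le\lambda^N$.
\end{lemma}

\noindent{\it Proof of Proposition \ref{p1}, given Lemma \ref{core}.}
Let $\chi$ be a cut-off in the unit ball that equals $1$ on the ball of radius $1/2$. Let $\chi_T(t)$ pass from $1$ to $0$ on $[T-\lambda^{-0.6},T]$. With $\varpi=(\tau,k_2,k_3-\lambda)/\lambda$, define
\[
\Theta=\chi_T(t)\chi(y/\epsilon)\exp\bigl(-\gamma t+K\operatorname{arcsinh}(\lambda^{0.6}(T-t))-\delta\gamma|y|^2\bigr),\qquad
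m=\chi(\varpi/\epsilon)e^{-\delta\gamma|\varpi|^2}.
\]
For $T\le\epsilon$ the pair $(\tilde\xi,\tilde\pi)=m(D)\Theta(\xi,\pi)$ is localized. The time weight turns $\partial_t$ into $\partial_\Gamma$, so this pair solves \eqref{D}. Its source $\tilde F$ has three parts. Below, $c$ is an absolute constant.

(a) The original sources contribute at most $\lambda^{K+c}\|p_1^\lambda(f,h,\partial_th,g)\|$, if $p_1=1$ near the supports of $\Theta$ and $m$.

(b) Derivatives of $\chi_T$ contribute at most $\lambda^c\cS$. Derivatives of the other two cut-offs contribute at most $\lambda^{K+c-\delta L\epsilon^2/4}\cS$, which is less than $\cS$ for large $L$.

(c) The lower-order terms of \eqref{L1}, \eqref{L2} contribute $O(1)\tilde U$. A derivative of the Gaussian in $y$ gives a factor $O(\delta\gamma)$. A derivative of the Gaussian in frequency gives a factor $O(\delta\gamma/\lambda)$. Hence the commutators add $O(\delta\gamma)\tilde U$ to $f$. They add $O(\delta\gamma)\tilde\xi+O(\delta\gamma/\lambda)(\tilde\sz,\tilde\pi)$ to $h$, and $O(\delta\gamma/\lambda)(\bY\tilde\phi,\gamma\tilde\phi)$ to $g$. Finally, $[m,\Gamma]=O(\gamma\Gamma^2/\lambda)=o(\Gamma)$. So this part of $\tilde F$ has $[\cdot]_*$ norm at most $(C\delta+o(1))[\tilde U]$.

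The operators in (c) are tangential pseudodifferential operators, with derivatives of $\Gamma(t)$ as additional factors. The symbol $W$ depends only on a spatial frequency, and $|W'|\le N\lambda^{-1/2}W$. Conjugation by $W$ therefore changes these operators by a relative error $o(1)$, and (c) also holds with $W$ inserted in both norms. For small $\delta$, Lemma \ref{core} gives
\[
\|\tilde\phi\|\le\lambda^{2N+c}\bigl(\lambda^K\|p_1^\lambda(f,h,\partial_th,g)\|+\cS\bigr).
\]
On the set where $Lt\le1$, $\delta L(|y|^2+|\varpi|^2)\le1$ and $T-t\ge\frac12\lambda^{-0.55}$, the product $m\Theta$ is at least $\lambda^{K/20-2}$. We take $T\le1/L$, support $p_0$ in the interior of this set, and invert the two weights there. The choice $K\ge20(2N+c+10)$ finishes the proof. \hfill$\square$

\medskip
Two simple bounds are used in the proof of Lemma \ref{core}. Pairing $\partial_\Gamma\xi=\sv$ with $\Gamma^2\xi$ gives $[\Gamma\xi]\lesssim[\sv]$, and the second equation of \eqref{D} then controls $\dv\xi$. So it suffices to estimate
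\[
V=(\sv,\sz,\pi;\ \phi,\lambda^{-1/2}\bY\phi).
\]
Next, $\|w|_{y_1=0}\|^2\le2\|w\|\|\partial_1w\|$ and $\partial_1\xi^1=\dv\xi-\partial_2\xi^2-\partial_3\xi^3$. For localized pairs this gives
\begin{equation}\label{trace}
\|(\partial_\Gamma\phi,X\phi)\|\lesssim\lambda^{1/2}\|U\| ,
\end{equation}
and the same holds with the weights $\Gamma^{1/2}$ and $W$.

\subsection{``Super-Alfv\'enic'' case}

Let $\fD<0$, and let $b_0\ne0$ be the value of $b_2$ at the origin. We make the time-dependent change of $y'$ that is the identity on $\{y_2=0\}$ and turns $b$ into $b_0\partial_2$. It is tangent to the identity at the origin, so pairs remain localized, with $3\epsilon$ replaced by $C\epsilon$. We transform $\xi,\sv,\sz,\phi$ as densities.

Now $Y=b_0\partial_2$. The fields $\partial_t$ and $X$ become tangential fields $\mathsf D=\partial_t+u_j\partial_j$ and $X=X_j\partial_j$, with $u_j=O(\epsilon)$ and $X_3=O(\epsilon)$. Computing their brackets with $b$ from \eqref{base}, we find
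\[
b_0\,\partial_2u_3=-\beta+O(\epsilon),\qquad b_0\,\partial_2X_3=-\kappa/\rho+O(\epsilon).
\]
Let $\mathsf D_\Gamma=\mathsf D+\Gamma$. Modulo linear combinations of the components of $U$ and $F$, system \eqref{D} gives the symmetric system
\begin{equation}\label{first}
\begin{gathered}
\sM\mathsf D_\Gamma\sv-\sM_TX\sz+\nabla\pi-\se X\pi\equiv0,\qquad
\sM_T(\mathsf D_\Gamma\sz-X\sv)\equiv0,\\
\sr\,\mathsf D_\Gamma\pi+\dv\sv-\se\cdot X\sv\equiv0 .
\end{gathered}
\end{equation}
On the boundary, $-\sv^1=\mathsf D_\Gamma\phi+O(1)\phi$.

Define the Fourier multipliers
\begin{equation}\label{W}
W=\exp\bigl(\pm N\operatorname{arcsinh}(\lambda^{-1/2}k_2)\bigr),\qquad G=\lambda(\lambda+k_2^2)^{-1/2},
\end{equation}
where $\pm$ is the sign of $-\beta/b_0$. Then $W'=\pm N\lambda^{-1}GW$ and $\lambda|W''|\le C_NW$. The multiplier $W$ commutes with $\nabla$, $\dv$, $Y$ and $\Gamma$. On localized functions
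\begin{equation}\label{conj}
\begin{aligned}
W\mathsf DW^{-1}&=\mathsf D+N\bigl(|\beta/b_0|+O(\epsilon)\bigr)G+O_N(1),\\
WXW^{-1}&=X+N\bigl(\mp\kappa/(\rho b_0)+O(\epsilon)\bigr)G+O_N(1).
\end{aligned}
\end{equation}
For a coefficient $c$ we have $WcW^{-1}=c+O(NG/\lambda)$. Since $\mathsf D_\Gamma$ and $X$ are $O(\epsilon\lambda)$, the commutators with $\sM,\sM_T,\se,\sr$ in \eqref{first} are $O(\epsilon NG)$.

We apply $W$ to \eqref{first} and pair the result with $W(\sv,\sz,\pi)$. Below, a superscript $W$ means that $W$ has been applied.

\smallskip
\emph{Interior terms.} The damping gives a positive multiple of $[(\sv,\sz,\pi)^W]^2$. The terms with $G$ in \eqref{conj} give $N/|b_0|$ times the quadratic form
\[
|\beta|\bigl(\sv\cdot\sM\sv+\sz\cdot\sM_T\sz+\sr\pi^2\bigr)\pm\frac{2\kappa}\rho\bigl(\sv\cdot\sM_T\sz+\pi\,\se\cdot\sv\bigr),
\]
for one of the two signs, evaluated at $G^{1/2}(\sv,\sz,\pi)^W$. Because $\sM_T\le\rho\sM$,
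\[
2|\sv\cdot\sM_T\sz|\le\sqrt\rho\,(\sv\cdot\sM\sv+\sz\cdot\sM_T\sz).
\]
So the form is positive definite on $\{\pi=0\}$, because $\rho\beta^2>\kappa^2$.

The pressure is small. Indeed, $\partial_3$ is elliptic of size $\lambda$, and the third component of the first equation in \eqref{first} gives
\[
\|G^{1/2}\pi^W\|\lesssim\epsilon\|G^{1/2}(\sv,\sz)^W\|+o(1)\bigl([U^W]+[F^W]_*\bigr).
\]
Here we used $G\le\lambda^{1/2}$ and $\|F^W\|\le C_K\lambda^{0.3}[F^W]_*$. In the same way, the last equation of \eqref{first} and the trace inequality give
\begin{equation}\label{traceG}
\lambda^{-1/2}\|G^{1/2}W\sv^1|_{y_1=0}\|\lesssim\|G^{1/2}V^W\|+o(1)\bigl([U^W]+[F^W]_*\bigr).
\end{equation}

\emph{Boundary term.} It equals $\operatorname{Re}\langle W\pi,-W\sv^1\rangle$. We write
\[
\pi=\phi+\bY^*\cN\bY\phi+(a'-1)\phi+g ,
\]
the contribution of $\mathcal K$ being negligible. By \eqref{conj}, the first two terms yield positive multiples of
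\[
[(\phi,\lambda^{-1/2}\bY\phi)^W]^2\quad\text{and}\quad N\|G^{1/2}(\phi,\lambda^{-1/2}\bY\phi)^W\|^2 .
\]
The commutator of $W$ with $\cN$ is $O(NG\lambda^{-2})$, and $GY=O(\lambda)$. So it contributes $O_N(\|U^W\|^2)$. The commutators of $W$ with the regularizing fields contribute $O(\sqrt{\epsilon_1}N)$ times $\|G^{1/2}V^W\|^2$, up to the errors in \eqref{traceG}.

Two terms remain. One is $(a'-1)\phi$. The other comes from $[Y,\mathsf D]=O(\lambda)$; this is the troublesome term of \cite{T10}. By \eqref{traceG}, both are bounded by $C\lambda^{1/2}\|G^{-1/2}\phi^W\|$ times the right-hand side of \eqref{traceG}. The identity $\lambda G^{-1}=G(1+k_2^2/\lambda)$ gives
\[
\lambda\|G^{-1/2}\phi^W\|^2=\|G^{1/2}\phi^W\|^2+b_0^{-2}\lambda^{-1}\|G^{1/2}Y\phi^W\|^2\lesssim\|G^{1/2}V^W\|^2 .
\]

Altogether,
\begin{multline*}
[V^W]^2+N\|G^{1/2}V^W\|^2\le C(1+\epsilon N+\sqrt{\epsilon_1}N)\|G^{1/2}V^W\|^2\\
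+C[F^W]_*[U^W]+o(1)\bigl([U^W]^2+[F^W]_*^2\bigr).
\end{multline*}
We take $\epsilon,\epsilon_1$ small and $N$ large. The bound $[\Gamma\xi^W]\lesssim[\sv^W]$ persists, because the term with $G$ in $W\mathsf DW^{-1}$ is positive. This proves Lemma \ref{core} for $\fD<0$, whatever the value of $a$.

\subsection{``Sub-Alfv\'enic'' case}

Let $\fD>0$ and $a+\sqrt\fD>0$. We work in the coordinates of \eqref{base}. Write $\xi'=(\xi^1,\xi^3)$ and $\xi_\parallel=B\cdot\sM\xi$.

\smallskip
\emph{Step 1. Following the collinear point.}
For a real function $\theta(t,y')$ let $M=\partial_t+\theta X$. We pair the first equation of \eqref{D} with $\sv+\theta\sz$ and integrate by parts. We use $\partial_\Gamma\sz=X\sv$, the equation obtained by applying $M+\Gamma$ to the second equation of \eqref{D}, and \eqref{trace}. The commutator $[M,\cN]$ has order $-1$, and $[M,Z_j]$ is a combination of the $Z_i$. We get
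\begin{equation}\label{Etheta}
\int\Gamma E_\theta\,dt\lesssim[F]_*[U]+\|U\|^2+\lambda^{-1/2}\|[M,Y]\phi\|\,\|U\|,
\end{equation}
where
\[
E_\theta=\operatorname{Re}\int\bigl(\bar\sv\cdot\sM\sv+2\theta\,\bar\sv\cdot\sM\sz+\bar\sz\cdot\sM_T\sz+\sr|\pi|^2\bigr)dy+\langle\cW\phi,\phi\rangle .
\]
Choose $\theta=-\partial_tb_3/Xb_3$, which is possible since $\kappa\ne0$. Then $Mb_3=0$. Hence $[M,Y]$ is a multiple of $X$ plus a function, and by \eqref{trace} the last term in \eqref{Etheta} is $O(\|U\|^2)$.

At the origin $\theta^2/\rho=\rho\beta^2/\kappa^2=:m_A^2<1$. Up to $O(\epsilon)$, the components $1$ and $3$ contribute
\[
\rho\|\sv'+\theta\sz'\|^2+(1-m_A^2)\rho^2\|\sz'\|^2
\]
to $E_\theta$. In the next three inequalities the norms are taken at a fixed time. Since $\partial_1\sz^1=-\partial_3\sz^3+O(\epsilon\lambda)U$, the trace inequality gives
\[
\|X\phi\|^2\le\lambda\bigl(\|\sz'\|^2+C\epsilon\|U\|^2\bigr).
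\]
Also
\[
\langle\cW\phi,\phi\rangle\ge(a-C\epsilon)\|\phi\|^2+(1-C\epsilon)\lambda^{-1}\|\bY\phi\|^2 .
\]
Finally, with $\rho$ frozen at the origin, $[\rho X,Y]=i\kappa\lambda+O(\epsilon\lambda)$. The uncertainty inequality therefore gives
\[
(1-m_A^2)\rho^2\|X\phi\|^2+\|Y\phi\|^2\ge2\sqrt{1-m_A^2}\,\|\rho X\phi\|\|Y\phi\|\ge(\sqrt\fD-C\epsilon)\lambda\|\phi\|^2 .
\]
As $a+\sqrt\fD>0$, the form $E_\theta$ controls all of $V$ except $\sv^2$ and $\sz^2$. Thus
\begin{equation}\label{step1}
[U]^2\lesssim[\partial_\Gamma\xi_\parallel]^2+[X\xi_\parallel]^2+[F]_*^2 .
\end{equation}
The same computation with $\theta=0$ shows that $E_0$ controls all of $V$, because $a+|\kappa|>0$.

It remains to estimate $\xi_\parallel$. Contracting the first equation of \eqref{D} with $B$ gives the equation of slow waves,
\begin{equation}\label{slow}
\partial_\Gamma^2\xi_\parallel-\mu\rho X^2\xi_\parallel+\mu X\pi=B\cdot f+O(U).
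\end{equation}
At the origin their speed is $c_T=\sqrt\mu\,c_A<c_A$.

\smallskip
\emph{Step 2. Elliptic estimates.}
Fix $c_T<c_1<c_2<c_A$ and let $\nu_0=R\lambda^{1/2}$. Take a dyadic partition of unity
\[
1=\chi_0+\sum_{\nu>\nu_0}(\chi^c_\nu+\chi_\nu^o)
\]
in the variables $(\tau,k_2)$. The function $\chi_0$ is supported in $|(\tau,k_2)|\lesssim\nu_0$. The other two are supported in $|(\tau,k_2)|\simeq\nu$, with $|\tau|\le c_2|k_2|$ for $\chi^c_\nu$ and $|\tau|\ge c_1|k_2|$ for $\chi^o_\nu$. Only $\nu\lesssim\epsilon\lambda$ occurs. A tilde denotes a slightly larger cut-off of the same kind.

In this step we regard the terms with $\Gamma$ as sources. Put
\[
\cE=\|U\|,\qquad\cF=\|F\|+\|\Gamma U\| .
\]
Then
\begin{equation}\label{sizes}
\log\lambda\ \cE^2\le L^{-1}[U]^2,\qquad \cF\le C_K\lambda^{0.3}([U]+[F]_*).
\end{equation}

Let $\chi$ be one of the cut-offs, with scale $\nu$. Its commutator with a coefficient is $O(\nu^{-1})$. So $\chi(\xi,\pi)$ solves the undamped system with an interior source $O(\cF)$. On the boundary, $[\chi,Y]=O(\lambda/\nu)$ and $[Y,[\chi,Y]]=O(\lambda^2/\nu^2)$. Moving one factor $\bY$ to the right in each term of $[\chi,\cW]$, we obtain
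\begin{equation}\label{comm}
\lambda^{1/2}\|[\chi,\cW]\phi\|\lesssim\frac\lambda\nu\Bigl(\lambda^{-1/2}\|\bY\tilde\chi\phi\|+\frac{\lambda^{1/2}}\nu\|\tilde\chi\phi\|\Bigr)\lesssim\frac\lambda\nu\,\cE .
\end{equation}

Since $\sM^{-1}\se$ is parallel to $B$, the components $i=1,3$ satisfy
\[
(\partial_t^2-\rho X^2)\xi^i+(\sM^{-1}\nabla\pi)^i=O(\cF).
\]
Solving these two equations for $\partial_3\pi$, we find
\begin{equation}\label{e1}
\lambda\|\chi\pi\|\lesssim\|(\partial_t^2,\partial_2^2)\chi\xi'\|+\cF\lesssim\nu\cE+\cF .
\end{equation}
Equation \eqref{slow} is elliptic on the support of $\chi^o_\nu$. Together with \eqref{e1} it gives
\begin{equation}\label{e2}
\nu\|\chi^o_\nu\xi_\parallel\|\lesssim\frac\nu\lambda\cE+\frac\cF\nu .
\end{equation}

Now let $\chi=\chi_\nu^c$ and $\hat\xi=\chi\xi$. Let $\hat\xi_\perp$ be the component of $\hat\xi$ that is $\sM$-orthogonal to $B$. It has the same components $1$ and $3$ as $\hat\xi$. Moreover, $\se\cdot\hat\xi_\perp=0$, $\sM_T\hat\xi_\perp=\rho\sM\hat\xi_\perp$ and $\|\dv\hat\xi_\perp\|\lesssim\cE$. The trace inequality gives
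\begin{equation}\label{tr2}
\|\chi\phi\|\lesssim\lambda^{1/2}\|\hat\xi'\|+\lambda^{-1/2}\cE .
\end{equation}
We pair the equation for $\hat\xi$ with $\hat\xi_\perp$. Since $c_2<c_A$, the second-order terms give a positive multiple of $\nu^2\|\hat\xi'\|^2$. Using \eqref{comm} and \eqref{tr2}, we get
\[
\nu^2\|\hat\xi'\|^2+\lambda^{-1}\|\bY\chi\phi\|^2\lesssim\|\chi\pi\|\,\cE+\|\chi\phi\|^2+\Bigl(\cF+\frac\lambda\nu\cE\Bigr)\Bigl(\|\hat\xi'\|+\frac\cE\lambda\Bigr).
\]
We estimate $\chi\pi$ by the first inequality in \eqref{e1}, and $\chi\phi$ by \eqref{tr2}. For large $R$ the term $C\lambda\|\hat\xi'\|^2$ is absorbed. The result is
\begin{equation}\label{e3}
\nu\|\chi^c_\nu\xi'\|+\lambda^{-1/2}\|\bY\chi_\nu^c\phi\|\lesssim\Bigl(\frac\nu\lambda+\frac\lambda{\nu^2}\Bigr)\cE+\frac\cF\nu .
\end{equation}
Inserting this into \eqref{e1} gives
\begin{equation}\label{e4}
\nu\|\chi^c_\nu\pi\|\lesssim\Bigl(\frac{\nu^3}{\lambda^2}+1\Bigr)\cE+\frac\nu\lambda\cF .
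\end{equation}
These estimates also hold for the enlarged cut-offs.

\smallskip
\emph{Step 3. The slow waves.}
We split the frequencies at $\nu=\lambda^{2/3}$ and write $1=\chi^\flat+\chi^c+\chi^o$. Here $\chi^\flat$ is the sum of all pieces with $\nu<\lambda^{2/3}$, and $\chi^c,\chi^o$ are the sums of the remaining $\chi^c_\nu$ and $\chi_\nu^o$. These three multipliers vary on scales $\gtrsim\lambda^{2/3}\gg\Gamma$. So they are bounded in $[\cdot]$ and $[\cdot]_*$, and their commutators with $\Gamma$ are $o(\Gamma)$. Put
\[
\mathcal Q=[F]_*[U]+o(1)\bigl([U]^2+[F]_*^2\bigr)+(R^2+\log\lambda)\,\cE^2 .
\]
By \eqref{sizes}, the terms $\lambda^{-1/3}\log\lambda\ \cE\cF$ and $\cF^2/\lambda$ are $O(\mathcal Q)$.

(i) We apply \eqref{e2} to $\Gamma^{1/2}(\xi,\pi)$. For this pair $\cE\lesssim[U]$ and $\cF\le C_K\lambda^{0.6}([U]+[F]_*)$. Summing over $\lambda^{2/3}\le\nu\lesssim\epsilon\lambda$ gives
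\[
[(\partial_\Gamma,X)\chi^o\xi_\parallel]^2\lesssim\epsilon^2[U]^2+\mathcal Q .
\]

(ii) For $\nu\ge\lambda^{2/3}$, estimates \eqref{e3}, \eqref{tr2} and the first inequality of \eqref{comm} give
\[
\lambda^{1/2}\|\chi^c_\nu\phi\|+\lambda^{1/2}\|[\chi_\nu^c,\cW]\phi\|\lesssim\cE+\lambda^{-1/3}\cF .
\]
There are $O(\log\lambda)$ values of $\nu$. We apply \eqref{Etheta} with $\theta=0$ to $\chi^c(\xi,\pi)$. The bound above controls both the term with $[\partial_t,Y]=O(\lambda)$ and the boundary source $[\chi^c,\cW]\phi$, which is paired with $\partial_\Gamma\chi^c\phi$. Since $E_0$ is coercive,
\[
[(\partial_\Gamma,X)\chi^c\xi_\parallel]^2\lesssim\mathcal Q .
\]

(iii) We divide \eqref{slow} by $\mu$, apply $\chi^\flat$, and pair with $\partial_\Gamma\chi^\flat\xi_\parallel$. This gives
\[
[(\partial_\Gamma,X)\chi^\flat\xi_\parallel]^2\lesssim\mathcal Q+|\langle X\chi^\flat\pi,\partial_t\chi^\flat\xi_\parallel\rangle|+|\langle\chi^\flat\pi,\Gamma X\chi^\flat\xi_\parallel\rangle| .
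\]
By \eqref{e1}, the last term is at most $C(\lambda^{-1/3}\cE+\cF/\lambda)\cF\lesssim\mathcal Q$. The other term is at most the sum of $C\nu\|\chi\pi\|\,\|\partial_t\tilde\chi\xi_\parallel\|$ over the pieces $\chi$ of $\chi^\flat$. We use \eqref{e1} for $\chi_0$, estimates \eqref{e1} and \eqref{e2} for $\chi^o_\nu$, and \eqref{e4} for $\chi_\nu^c$. The respective bounds are
\[
R^2\cE^2+\frac{\nu_0}\lambda\cE\cF,\qquad
\frac{\nu^3}{\lambda^2}\cE^2+\frac\nu\lambda\cE\cF+\frac{\cF^2}\lambda,\qquad
\Bigl(\frac{\nu^3}{\lambda^2}+1\Bigr)\cE^2+\frac\nu\lambda\cE\cF .
\]
Their sum over $\nu<\lambda^{2/3}$ is $O(\mathcal Q)$.

Inserting (i)--(iii) into \eqref{step1}, we obtain
\[
[U]^2\le C\bigl(\epsilon^2+L^{-1}+o(1)\bigr)[U]^2+C[F]_*[U]+C[F]_*^2 .
\]
This completes the proof of Lemma \ref{core}. \hfill$\square$

\section{Well-posedness}

\subsection{Conormal estimate}

We consider \eqref{L1}--\eqref{L3} with $h=0$. For the existence proof we add to \eqref{L1} a second regularizing term $\epsilon_2\sum_{j\ge1}Z_j^*Z_j\xi$, with $0\le\epsilon_2\le1$. Solutions vanish for $t<0$, and all conormal derivatives of $\xi,\pi,\dv\xi,\nabla\pi$ are assumed to lie in $L^2$. Put
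\[
E_s(t)=\|\phi\|^2_{H^s}+\sum_{|\alpha|\le s}\Bigl(\|Z^\alpha(\xi,\xi_t,X\xi,\dv\xi,\pi)\|^2_{L^2}+\|\bY Z^\alpha\phi\|^2_{H^{-1/2}}+\epsilon_2\sum_{j\ge1}\|Z_jZ^\alpha\xi\|_{L^2}^2\Bigr).
\]
For even $s\ge8$ let
\[
\cR_s=\|(f,g)\|_{s+d}+\|E_s^{1/2}\|_{L^2(0,T)}+\|\eta\|_{s+d}\|E_8^{1/2}\|_{L^2(0,T)} .
\]
The $H^{1/2}$ norm of the normal trace of a vector field is controlled by its divergence and its first conormal derivatives. Hence
\begin{equation}\label{tr3}
\sum_{|\alpha|\le s-1}\|Z^\alpha(\phi,\phi_t,X\phi)\|_{H^{1/2}}\lesssim E_s^{1/2}.
\end{equation}

\begin{lemma}\label{l1}
We have $\sup_{t\le T}E_s^{1/2}\le C_s\bigl(\cR_s+\|\phi\|_{L^1(0,T;H^{s+1/2})}\bigr)$, uniformly in $\epsilon_1$ and $\epsilon_2$.
\end{lemma}

\noindent{\it Proof.}
We apply $Z^\alpha$, $|\alpha|\le s$, letting the $Z_j$ act as Lie derivatives. These commute with $\nabla$, with $\dv$ and with the normal trace. So $Z^\alpha(\xi,\pi)$ solves the same system with sources $f_\alpha,h_\alpha,g_\alpha$ that contain no normal derivatives.

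Apart from $Z^\alpha f$ and terms $\epsilon_2Z^{s+1}\xi$, the functions $f_\alpha$ and $\partial_th_\alpha$ contain at most $s$ conormal derivatives of $(\xi,\xi_t,X\xi,\pi)$. By interpolation their space-time $L^2$ norms are at most $C_s\cR_s$.

Next, $g_\alpha-Z^\alpha g$ is a sum of terms $\cW^{(j)}Z^{\alpha'}\phi$ with $j\ge1$ and $|\alpha'|\le s-j$. Here $\cW^{(j)}$ is a $j$-fold commutator, of order one. We estimate $g_\alpha$ in $H^{1/2}$ and $\partial_tg_\alpha$ in $H^{-1/2}$. By \eqref{tr3}, the terms with $j=1$ are at most $C_s(E_s^{1/2}+\|\phi\|_{H^{s+1/2}})$. By (F2) and interpolation, the other terms are at most $C_s\cR_s$ in $L^2(0,T)$. We subtract the harmonic extension of $g_\alpha$ from $Z^\alpha\pi$. This moves $g_\alpha$ into $f_\alpha$ and $h_\alpha$, with the same bounds.

Now we pair \eqref{L1} with $\partial_tZ^\alpha\xi$ and use the time derivative of \eqref{L2}. This produces the time derivative of half the energy
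\[
\int\bigl(\xi_t\cdot\sM\xi_t+X\xi\cdot\sM_TX\xi+\sr\pi^2+\epsilon_2\textstyle\sum_j|Z_j\xi|^2\bigr)dy+\langle\cW\phi,\phi\rangle
\]
of $Z^\alpha(\xi,\pi)$. The term with $\partial_t\cW$ is at most
\[
C\|Z^\alpha\phi\|_{H^{1/2}}E_s^{1/2}\le C\bigl(E_s^{1/2}+\|\phi\|_{H^{s+1/2}}\bigr)E_s^{1/2}.
\]
We add a large multiple of $\|\phi\|_{H^s}^2+\sum\|Z^\alpha\xi\|^2$, whose time derivative obeys the same bound by \eqref{tr3}. If $Z^\alpha$ contains $\partial_t$, then $\|Z^\alpha\phi\|^2\lesssim\|Z^\alpha\xi\|E_s^{1/2}$. So the sum of the energies is now equivalent to $E_s$, up to $\|h_\alpha\|^2$ and the subtracted extensions. These are bounded by the integrals of their time derivatives. Integration in $t$ proves the lemma. \hfill$\square$

\begin{lemma}\label{l2}
Let $\epsilon_2=0$. For every $\delta>0$,
\[
\|\phi\|_{L^1(0,T;H^{s+1/2})}\le\delta\sup_{t\le T}E_s^{1/2}+C_{s,\delta}\cR_s .
\]
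\end{lemma}

\noindent{\it Proof.}
Let $P_\lambda$ be a Littlewood--Paley decomposition on $\Sigma$. The frequencies $\lambda\le\lambda_0$ contribute at most $C(\lambda_0)\cR_s$. For $\lambda>\lambda_0$ we first remove the last time layer:
\[
\|(1-\psi_\lambda)P_\lambda\phi\|_{L^1H^{s+1/2}}\lesssim\lambda^{-0.55}\lambda^{1/2}\sup\|\phi\|_{H^s}\le\lambda^{-0.05}\sup E_s^{1/2}.
\]
The sum of these terms is small if $\lambda_0$ is large. We estimate $\psi_\lambda P_\lambda\phi$ in $L^2H^{s+1/2}$.

The symbols of $\partial_t$, $X$ and $Y$ vanish simultaneously only over the collinear points, at $\tau=0$ and $k'$ parallel to $\omega$. For small $T$, finitely many of the sets $\{p_0=1\}$ from Proposition \ref{p1}, and their reflections, cover a neighborhood of these points. Outside this neighborhood the system $(\partial_t,X,Y)$ is elliptic. We apply this ellipticity to $\psi_\lambda Z^\alpha\phi$, for spatial derivatives with $|\alpha|\le s$. By \eqref{tr3} and the definition of $E_s$, the elliptic parts are square summable in $\lambda$, with total at most $C\cR_s$. The derivative of $\psi_\lambda$ adds at most $C\lambda^{-0.05}\sup E_s^{1/2}$ for each $\lambda$. So it remains to show that
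\begin{equation}\label{goal}
\|p_0^\lambda\psi_\lambda\phi\|\le C_s\lambda^{-s-3/2}\cR_s .
\end{equation}

Let $Q_\lambda$ be a cut-off in $y$ followed by a multiplier supported in $|k'|\simeq\lambda$, with symbol $1$ near the support of $p_1$. We apply Proposition \ref{p1} to $Q_\lambda(\xi,\pi)$. The equations express $\nabla\pi$ through conormal derivatives, so this pair has $\cS\le C_s\lambda^{5-s}\cR_s$.

Let $\mathcal L$ be the operator in \eqref{L1}--\eqref{L3}, and let $d_1$ be the exponent in Proposition \ref{p1}. The sources for $Q_\lambda(\xi,\pi)$ are $(f,0,g)-\mathcal Lw$, where $w=(1-Q_\lambda)(\xi,\pi)$. Put $l=s+d_1+2$. Since $\partial_3$ is elliptic on the support of $p_1$, we gain $\lambda^{-l}$ at the cost of applying $\partial_3^l$. For $(f,g)$ this gives the required bound. For $w$ we write
\[
\partial_3^l\mathcal Lw=\sum_j\binom lj\mathcal L^{(j)}\partial_3^{l-j}w,
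\]
where $\mathcal L^{(j)}$ is the $j$-fold commutator with $\partial_3$.

For $j\le d_1+8$, the operator $p_1^\lambda\mathcal L^{(j)}\partial_3^{l-j}(1-Q_\lambda)$ is tangentially smoothing, because the symbols have disjoint supports. Only a fixed number of derivatives of $\eta$ is needed to bound these terms by $C_s\cR_s$. For $j>d_1+8$, at most $s-2$ derivatives fall on the solution, and (F2) and interpolation again give $C_s\cR_s$.

Thus the first term in Proposition \ref{p1} is $O(\lambda^{-s-2}\cR_s)$, and so is the second. This proves \eqref{goal}. \hfill$\square$

\medskip
Both lemmas hold with any $T'\le T$ in place of $T$. We combine them and apply Gronwall's lemma, first for $s=8$ and then for general $s$. For $\epsilon_2=0$ we obtain
\begin{equation}\label{con}
\sup_{t\le T}E_s^{1/2}\le C_s\bigl(\|(f,g)\|_{s+d}+\|\eta\|_{s+d}\|(f,g)\|_d\bigr),
\end{equation}
uniformly for small $\epsilon_1\ge0$.

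\subsection{Proof of Theorem \ref{t3}}

\emph{Existence.} Let $\epsilon_1,\epsilon_2>0$, and eliminate $\pi$ by \eqref{L2}. The weak form of the problem is then a second-order evolution equation on the space
\[
\mathcal V=\{\xi\in L^2:\ Z_j\xi\in L^2\ (j\ge1),\ \dv\xi\in L^2\}.
\]
On this space $\phi\in H^{1/2}$. The bilinear form is bounded on $\mathcal V$ and smooth in $t$. Up to lower-order terms it is symmetric, and it is coercive modulo $L^2$. The Galerkin method \cite[Ch.~3]{LM} and differentiation in $t$ give a solution in $C^\infty([0,T];\mathcal V)$. The flows of the $Z_j$ preserve $\mathcal V$, so difference quotients along them show that all $Z^\alpha\xi$ lie in the same space.

Since $\|\phi\|_{H^{s+1/2}}\lesssim\epsilon_1^{-1/2}E_s^{1/2}$, Lemma \ref{l1} and Gronwall's lemma give bounds independent of $\epsilon_2$. We let $\epsilon_2\to0$. Then we use \eqref{con} and let $\epsilon_1\to0$. The limit satisfies \eqref{con}, which also implies uniqueness.

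\smallskip
\emph{Normal derivatives.} Near any point of $\Sigma$ we use coordinates with $X=B_0\partial_2$. We split $\mathcal U=(\xi,\xi_t,X\xi,\pi)$ into two parts. The part $\mathcal U_n$ consists of $\pi$ and the components with index $1$, and $\mathcal U_c$ is the rest.

Equation \eqref{L2} and the first component of \eqref{L1} express $\partial_1\mathcal U_n$ through $f$, $\mathcal U$ and the first tangential derivatives of $\mathcal U$. The other two components of \eqref{L1} form a symmetric hyperbolic system for $\mathcal U_c$ in the variables $(t,y_2)$, with $y_1$ and $y_3$ as parameters. Its source consists of $f$, $\mathcal U_n$ and the first tangential derivatives of $\mathcal U_n$. For small $T$, finitely many domains of determinacy of such systems cover a neighborhood of $[0,T]\times\Sigma$.

Let $j\ge1$ and apply $Z^\alpha\partial_1^j$ to the system for $\mathcal U_c$. The source contains $Z^{|\alpha|+1}\partial_1^j\mathcal U_n$. This is expressed through $Z^{|\alpha|+2}\partial_1^{j-1}\mathcal U$, which has the same weight $|\alpha|+2j$. Induction on $j$ therefore shows that $\mathcal U$ is smooth. The energy estimate for this system, with (F1), Gronwall's lemma and \eqref{con} for $j=0$, gives \eqref{tame}. \hfill$\square$

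\subsection{Proof of Theorem \ref{t1}}

For a basic state $\eta=\eta^a+u$ let $\Phi(u)=(\mathbb P(\eta),\mathbb B(\eta))$ for $t\ge0$, and let $\Phi(u)=0$ for $t<0$. By compatibility this function is smooth, and $\|\Phi(0)\|_d\to0$ as $T\to0$. By (F1) and (F2), $\Phi$ and its first two derivatives satisfy tame estimates with loss $d$.

We use the classical Nash--Moser scheme, see \cite{Ham}. Let $u_0=0$, $\eta_n=\eta^a+u_n$, $\Phi_n=\Phi(u_n)$ and $\theta_{n+1}=\theta_n^{3/2}$. Let $\zeta_n$ be the solution from Theorem \ref{t3} with basic state $\eta_n$ and source $-\Phi_n$. Set $u_{n+1}=u_n+S_{\theta_n}\zeta_n$. By \eqref{Bprime},
\[
\Phi_n+\Phi'(u_n)\zeta_n=\bigl(0,\ \zeta_{n,\rm tan}\cdot\nabla_{\Sigma(t)}\mathbb B(\eta_n)\bigr),
\]
and this error is quadratic. Put $A_m=\|\eta^a\|_m$. We prove by induction that
\[
\|u_n\|_{3d}\le1,\qquad\|\Phi_n\|_d\le\theta_n^{-20d}.
\]

Estimate \eqref{tame} gives $\|\zeta_n\|_{m-2d}\le C_m\|\eta_n\|_m$. Hence $\|\eta_{n+1}\|_m\le C_m\theta_n^{2d}\|\eta_n\|_m$. Since $\prod_{j<n}\theta_j\le\theta_n^2$, it follows that
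\[
\|\eta_n\|_m\le C_m\theta_n^{5d}A_m\quad\text{for every }m,
\]
with constants independent of $n$ and of $\theta_0\ge2$. Interpolation between the indices $d$ and $31d$ gives $\|\Phi_n\|_{4d}\le C\theta_n^{-17d}$. Therefore $\|\zeta_n\|_{2d}\le C\theta_n^{-17d}$ and $\|\zeta_n\|_{3d}\le C\theta_n^{-15d}$. By Taylor's formula,
\[
\|\Phi_{n+1}\|_d\le C\bigl(\|\zeta_n\|_{2d}+\|\Phi_n\|_{2d}\bigr)^2+C\theta_n^{-40d}\|\zeta_n\|_{42d}\le C\theta_n^{-34d}.
\]
The induction closes if $\theta_0$ is large and then $T$ is small.

In a higher norm the same formula gives $\|\Phi_{n+1}\|_m\le C_m\theta_n^{-11d}A_{m+43d}$. Then \eqref{tame} gives $\|\zeta_{n+1}\|_m\le C_m\theta_n^{-d}A_{m+44d}$. So $u_n$ converges in every norm to a solution, and $\|u\|_m\le C_mA_{m+44d}$.

The choice of $T$ involved only finitely many derivatives of the data and the margins in the open condition \eqref{stab}. Each constant $C_m$ involves the data only up to order $m$ plus a fixed number. After renaming $d$, this gives the uniformity stated in the theorem.

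For uniqueness, let $\eta+u$ be another smooth solution. The equation determines all time derivatives at $t=0$, so $u$ vanishes there to infinite order. The pair $(\mathbb P'u,\mathbb B_e'u)$ is quadratic in $u$. By \eqref{tame}, on $[0,t]$ we have
\[
\|u\|_0\le C\|u\|_{2d}^2\le C\|u\|_0\|u\|_{4d}.
\]
The last factor tends to zero as $t$ decreases to the last time up to which $u$ vanishes. Hence $u\equiv0$. \hfill$\square$

\section{Non-existence}

Let $\fD>0$ and $a+\sqrt\fD<0$ at the origin of the coordinates \eqref{base}. We linearize about $\eta^a$. We construct a rapidly decaying approximate solution of the linearized problem and test a hypothetical nonlinear solution against it.

\subsection{A decaying wave packet}

Let $\hbar=\lambda^{-1/2}$ and
\[
t=\hbar\sigma,\qquad y=(\hbar^2r,\hbar x,\hbar z).
\]
Let $\mathfrak S$ be the Schwartz space on $\{\sigma\ge0,\ r\ge0\}$. We use the same letter for functions that do not depend on $r$. We look for a formal solution of the homogeneous problem \eqref{L1}--\eqref{L3} of the form
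\[
(\xi,\pi)=e^{i\lambda y_3}\sum_{j\ge0}\hbar^j(\xi_j,\pi_j)(\sigma,r,x,z),\qquad (\xi_j,\pi_j)\in\mathfrak S .
\]
We expand the coefficients and the symbol of $\cN$ in Taylor series. Each power of $\hbar$ then comes with a differential operator with polynomial coefficients. So each $(\xi_j,\pi_j)$ has to solve
\begin{equation}\label{lead}
\begin{gathered}
\rho\Box\xi^1+\partial_r\pi=F_1,\qquad\rho\Box_T\xi^2=F_2,\qquad\rho\Box\xi^3+i\pi=F_3,\qquad\partial_r\xi^1+i\xi^3=F_0,\\
\pi+(a-\mathsf Y^2)\xi^1=F_4\quad\text{at }r=0 .
\end{gathered}
\end{equation}
The right-hand sides lie in $\mathfrak S$. They are determined by the previous terms and vanish for $j=0$. The coefficients are frozen at the origin, and
\[
\Box=\partial_\sigma^2-c_A^2\partial_x^2,\qquad\Box_T=\partial_\sigma^2-c_T^2\partial_x^2,\qquad
\mathsf Y=b_2\partial_x+i\Bigl(\beta\sigma+\frac{\kappa x}{|H|}+z\,\partial_3b_3\Bigr).
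\]

\begin{lemma}\label{l3}
Problem \eqref{lead} is solvable in $\mathfrak S$ for all right-hand sides in $\mathfrak S$. The homogeneous problem has a solution in $\mathfrak S$ with $\xi|_{\sigma=0}\ne0$.
\end{lemma}

\noindent{\it Proof.}
The operators $\Box$ and $\Box_T$ are bijective on $\mathfrak S$: take the Fourier transform in $x$ and integrate from $\sigma=+\infty$. We solve
\[
(\partial_r^2-1)\pi=\partial_rF_1+iF_3-\rho\Box F_0,\qquad\pi|_{r=0}=0,
\]
and define $\xi$ by the first three equations of \eqref{lead}. The fourth equation follows because $\Box$ is injective.

To this solution we may add
\[
\xi=(1,0,-i)\Psi e^{-r},\qquad\pi=\rho\Box\Psi\,e^{-r},
\]
for any $\Psi(\sigma,x,z)\in\mathfrak S$. This changes the left-hand side of the boundary condition by $P\Psi$, where
\[
P=\rho\Box-\mathsf Y^2+a .
\]
It remains to show that $P$ is surjective on $\mathfrak S$ and has a suitable element in its kernel.

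Let $k$ be the Fourier variable dual to $x$. Since $\kappa\ne0$, conjugation by a multiplier $\exp i(l_1k^2+l_2zk)$, with suitable real $l_1,l_2$, removes the terms $b_2\partial_x$ and $iz\,\partial_3b_3$ from $\mathsf Y$. This multiplier preserves $\mathfrak S$ and commutes with $\Box$. In the variables $\sigma_1=\sigma/\sqrt\rho$ and $x_1=x/|H|$ we get
\[
P=\partial_{\sigma_1}^2-\partial_{x_1}^2+(\sqrt\rho\,\beta\sigma_1+\kappa x_1)^2+a .
\]
Since $\fD>0$, a Lorentz transformation turns this into
\[
P=\partial_{\sigma'}^2-\partial_{x'}^2+\fD\,x'^2+a .
\]
The half-space $\sigma\ge0$ is contained in $\{\sigma'\ge-|x'|\}$.

We extend the right-hand side to a Schwartz function on the whole space and expand it in Hermite functions of $x'$. The $j$th mode satisfies an equation with the operator $\partial_{\sigma'}^2+\Lambda_j$, where $\Lambda_j=(2j+1)\sqrt\fD+a$. If $\Lambda_j\ge0$, we integrate from $\sigma'=+\infty$. For the finitely many $j$ with $\Lambda_j<0$ we use the decaying Green function. The sum and all its derivatives decrease rapidly in $(x',z)$ and as $\sigma'\to+\infty$. They grow at most linearly as $\sigma'\to-\infty$. So the sum decreases rapidly on $\{\sigma'\ge-|x'|\}$, and $P$ is surjective.

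Finally, $\Lambda_0<0$ by hypothesis. The function
\[
\exp\bigl(-|\Lambda_0|^{1/2}\sigma'-\tfrac12\sqrt\fD\,x'^2-z^2\bigr)
\]
belongs to $\mathfrak S$, is annihilated by $P$, and does not vanish at $\sigma=0$. \hfill$\square$

\medskip
Fix $s$ and put $\varrho=\hbar^{1-1/s}$. We truncate the formal series at a high order, cut it off to the region $t+|y|\le\varrho$, and return to the variable $\zeta$. This gives a bounded family $\zeta_\hbar$ for which $\mathbb P'\zeta_\hbar$ and $\mathbb B_e'\zeta_\hbar$ are $O(\hbar^{3s})$ in $L^2$. It has the form $e^{i\lambda y_3}$ times an amplitude whose $j$th derivative in $y_3$ is $O(\hbar^{-j})$. Define
\[
\ell_\hbar(w)=\int_{\Omega^+}\rho_0\,w\cdot\zeta_\hbar(0,y)\,dy .
\]

We test $\ell_\hbar$ on the conjugate of the leading term of $\zeta_\hbar(0)$, multiplied by a nonnegative cut-off in $(r,x,z)$ supported in $r>0$. This function has $H^m$ norm $O(\hbar^{2-2m})$, and $\ell_\hbar$ takes on it a value of size $\hbar^4$. Hence
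\begin{equation}\label{lower}
\|\ell_\hbar\|_{(H^m_0)'}\ge C^{-1}\hbar^{2m+2}.
\end{equation}

\subsection{Proof of Theorem \ref{t2}}

Below, $c$ denotes absolute constants. Let $w\in H^m_0(\Omega^+)$ with $m\ge s$. Suppose that $\eta\in H^s_*$ is a solution with initial velocity $v_0+w$, and put $u=\eta-\eta^a$. Then $u(0)=0$ and $u_t(0)=w$.

By the equation, $\partial_t^ju(0)$ is a differential expression of order at most $j-1$ in $w$, and it vanishes for $w=0$. It therefore vanishes on $\Sigma$ to order $m-j-c$. Let $Z^\alpha$ be a spatial tangential derivative with $|\alpha|\le s-c$. Taylor's formula in $t$ gives
\begin{equation}\label{small}
|Z^\alpha(u,\nabla u,\nabla^2u)|\le C\varrho^{\,s-|\alpha|-c}\qquad\text{for }t\le\varrho,\quad\operatorname{dist}(y,\Sigma)\le\varrho .
\end{equation}

We have $\mathbb P(\eta)=\mathbb P(\eta^a)=0$, $\mathbb B(\eta)=0$ and $\mathbb B(\eta^a)=O(t^\infty)$. Hence
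\[
\mathbb P'u=R_1,\qquad\mathbb B'_eu=R_2+O(t^\infty),
\]
where $R_1$ and $R_2$ are the quadratic Taylor remainders. Let $l=s-c$. Each term of $\partial_3^lR_1$ contains at least two factors from \eqref{small}, with at most $l$ tangential derivatives in total. So
\[
|\partial_3^lR_1|\le C\varrho^{\,2s-l-c}\le C\varrho^{\,s-c}
\]
on the support of $\zeta_\hbar$. The remainder $R_2$ depends only on the traces of $u$ and $\nabla u$ on $\Sigma$. By (F2), its $C^l(\Sigma)$ norm obeys the same bound for $t\le\varrho$.

Green's formula from Section 2.3 expresses $\ell_\hbar(w)$ as a sum of space-time integrals. Those in which the operators act on $\zeta_\hbar$, and the one containing $O(t^\infty)$, are $O(\hbar^{3s})$. The other two pair $R_1$ with $\zeta_\hbar$ and $R_2$ with its normal trace.

Consider a function $e^{i\lambda y_3}A$ with $\partial_3^jA=O(\hbar^{-j})$. Inverting $(i\lambda+\partial_3)^l$ by a finite Neumann series, we can write it as $\lambda^{-l}\partial_3^l$ of a bounded function with the same support, up to an error $O(\hbar^{3s})$. Integrating by parts $l$ times, we obtain
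\[
|\ell_\hbar(w)|\le C\lambda^{-l}\varrho^{\,s-c}+C\hbar^{3s}\le C(w)\,\hbar^{3s-c}\qquad\text{as }\hbar\to0 .
\]

If $2m+2<3s-c$, then by \eqref{lower} the functionals $\hbar^{c-3s}\ell_\hbar$ are unbounded in norm along any sequence $\hbar\to0$. By the Banach--Steinhaus theorem they are bounded only on a meagre subset of $H^m_0(\Omega^+)$. This subset contains every $w$ for which a solution exists. \hfill$\square$

\section{Concluding remarks/Open problems}

Theorems \ref{t1} and \ref{t2} decide the well-posedness of the problem whenever $\fD\ne0$ at all collinear points and $a+\sqrt\fD\ne0$ at the sub-Alfv\'enic ones. For a plasma initially at rest $\beta=0$, and the threshold is $a=-|\kappa|$ if $\kappa\ne0$. So magnetic shear along the field lines suppresses the violent Rayleigh--Taylor instability up to a finite level. A super-Alfv\'enic motion of the collinear line suppresses it at every level. Neither effect is visible with frozen coefficients.

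We have not treated collinear points with $\fD=0$, where the double characteristics change type. Such transitions are delicate even for scalar equations, see \cite{BN}. If $a<0$ at such a point and $\fD$ takes positive values at collinear points arbitrarily close to it, then Theorem \ref{t2} applies. If $a>0$ there, our argument gives no conclusion. In particular, Theorem \ref{t1} confirms the conjecture of \cite{T16} only for data without such points, while it shows that the sign condition in that conjecture is not necessary.

The equality $a+\sqrt\fD=0$ and the zeros of $H$ and $\cH$ on the interface are also not covered. Finally, the loss of derivatives in Theorem \ref{t1} depends on the data, and we have made no attempt to optimize it.

\end{document}
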